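\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\def\Z{{\mathbb Z}}
\def\P{{\mathbb P}}
\def\E{{\mathbb E}}
\def\eps{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title{\bf Oscillation of positive harmonic functions on groups and a strong Liouville theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a locally compact second countable group is amenable if and only if it carries a symmetric, absolutely continuous, fully supported random walk for which every nonnegative harmonic function is constant. For bounded harmonic functions this is the theorem of Rosenblatt and Kaimanovich--Vershik. A local form of the statement, an oscillation estimate, can be achieved on a finitely generated group exactly when the growth is subexponential. On the lamplighter group, which has exponential growth, we construct such a walk with finite moments of all orders less than two, and we show that the exponent two is the best possible.
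\end{abstract}

\section{Introduction}

Harmonic functions of random walks are among the main links between probability and the large scale structure of groups. For bounded functions the basic facts have long been known. On a non-amenable group every non-degenerate random walk has non-constant bounded harmonic functions \cite{Az,Fu}. Furstenberg conjectured that every amenable group carries a walk which has none, and this was proved by Rosenblatt \cite{Ro} and by Kaimanovich and Vershik \cite{KV}.

Let $G$ be a locally compact second countable group. We call a probability measure $\mu$ on $G$ \emph{admissible} if it is symmetric and equivalent to Haar measure. On a countable group this means that $\mu(x)=\mu(x^{-1})>0$ for all $x$. We say that $\mu$ has the \emph{strong Liouville property} if every nonnegative $\mu$-harmonic function is constant.

The known results tie this property to growth. It holds for symmetric walks on nilpotent groups (Margulis \cite{Ma}) and for symmetric finitely supported walks on groups of polynomial growth (Hebisch and Saloff-Coste \cite{HS}). Bougerol and \'Elie \cite{BE} showed that it fails, under a moment condition, on a class of groups of exponential growth that includes the polycyclic ones. Amir and Kozma \cite{AK} showed that it fails for finitely supported walks on every group of exponential growth. Polymerakis \cite{Po} proved the corresponding conjecture of Lyons and Sullivan \cite{LS} for coverings of compact manifolds.

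These results leave open the counterpart of Furstenberg's question for positive functions: which groups carry a walk with the strong Liouville property? We know of no earlier answer, and of no earlier example on a finitely generated group of exponential growth. Our first main result shows that amenability is the only obstruction.

\begin{thm}\label{t:main}
A locally compact second countable group is amenable if and only if it has an admissible measure with the strong Liouville property.
\end{thm}

We prove more in Theorem \ref{t:normal}. The measure can be taken arbitrarily close to any given admissible measure, and there is a version for amenable normal subgroups of arbitrary groups.

Growth turns out to govern a local form of the property. For a probability measure $\mu$ on a countable group $G$, consider the following oscillation estimate.

\medskip
\noindent{\bf (O)} : {\it For every finite $F\subset G$ and every $\eta>0$ there is a finite $D\subset G$ such that
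$$\max_F h\le(1+\eta)\min_F h$$
for all $h:G\to[0,\infty)$ that are harmonic in $D$.}
\medskip

Clearly (O) implies the strong Liouville property. For a transient walk it also implies that the Martin boundary is a single point.

\begin{thm}\label{t:osc}
A finitely generated group has an admissible measure satisfying {\rm (O)} if and only if it has subexponential growth.
\end{thm}

No moment condition can be added to Theorem \ref{t:main} in general. For instance, on $\Z_2\wr\Z^3$ every non-degenerate measure of finite entropy has non-constant bounded harmonic functions \cite{Er}. On the lamplighter group $\Z_2\wr\Z$ we find the exact threshold.

\begin{thm}\label{t:lamp}
Let $G=\Z_2\wr\Z$, and let $|\cdot|$ be a word length on $G$.
\begin{description}
\item{\rm(1)} There is an admissible $\mu$ with the strong Liouville property such that $\sum_x|x|^p\mu(x)<\infty$ for every $0<p<2$.
\item{\rm(2)} If $\mu$ is a symmetric probability measure with generating support and $\sum_x|x|^2\mu(x)<\infty$, then $\mu$ has a non-constant positive harmonic function.
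\end{description}
\end{thm}

Part (2) is included for sharpness. Results of this kind for affine recursions are known, see \cite{BBE,Br,AI}. Our theorems say nothing about finitely supported measures on groups of intermediate growth.

Our starting point is the work of Kim and Lee \cite{KL}, who proved an estimate like (O) for subordinate Brownian motions by the method of Bogdan, Kulczycki and Kwa\'snicki \cite{BKK}. Their idea is to isolate the long jumps, whose kernel is almost unchanged when the starting point moves. The contribution of these jumps to a nonnegative harmonic function is then nearly a mean exit time multiplied by a number that does not depend on the starting point \cite[Lemma 3.4]{KL}. This idea gives the positive half of Theorem \ref{t:osc}.

Under exponential growth no summable kernel is flat in this pointwise sense. A F\o lner measure is flat except on a set of small mass, but an unbounded harmonic function may put all its weight on that set. Our remedy is to add the exceptional \emph{paths} to $\mu$ as single steps. Harmonicity then bounds their total weight, simultaneously for all nonnegative harmonic functions. The added steps are not flat themselves, so we also add the paths that use two of them as successive records, and the construction closes up by a geometric series. As in \cite[Section 4]{KL}, we then show that Doob's conditioned process has infinitely many chances to forget its starting point.

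Mixtures of F\o lner measures at sparse scales come from \cite{KV,Ro}, and records among the steps are used in \cite{FHTV,EK}. Gou\"ezel \cite{Go} added long jumps to a walk in order to alter its Martin boundary on hyperbolic groups.

Section 2 collects definitions and the results that we quote. Theorem \ref{t:osc} is proved in Section 3. Section 4 contains the proof of Theorem \ref{t:main} and an application to stationary Radon measures. Section 5 treats the lamplighter group.

Throughout, $c_1,c_2,\dots$ are positive constants, numbered afresh in each proof. We write $e$ for the identity, $\delta_x$ for a point mass and $\la\nu,h\ra:=\int h\,d\nu$. For a finite signed measure $\nu$, $|\nu|$ is its variation measure and $\|\nu\|:=|\nu|(G)$. We put $\check\nu(A):=\nu(A^{-1})$ and call $\nu$ symmetric if $\check\nu=\nu$.

\section{Preliminaries}

The convolution $\nu*\nu'$ is the image of $\nu\otimes\nu'$ under $(x,s)\mapsto xs$, and $\nu^{*0}:=\delta_e$. Absolute continuity always refers to Haar measure. It is preserved by inversion and by convolution on either side with a finite measure.

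\begin{defn}
Let $\mu$ be a probability measure on $G$ and let $D\subset G$. A Borel function $h:G\to[0,\infty)$ is harmonic in $D$ if
$$h(x)=\int_G h(xs)\,\mu(ds)\qquad\text{for every }x\in D.$$
It is harmonic if this holds with $D=G$.
\end{defn}

Thus harmonic functions are nonnegative and finite by definition. If $h$ is harmonic, then so is $h(g\,\cdot)$ for every $g\in G$, and
\begin{equation}\label{e:harm}
\la\nu*\mu,h\ra=\la\nu,h\ra\qquad\text{for every finite measure }\nu.
\end{equation}

Every measure that we construct is a sum $\mu=\sum_{n\ge0}\mu_n$ of positive measures with $\mu_n\neq0$ for $n\ge1$. A step drawn from $\mu_n$ is said to have \emph{level} $n$. For $n\ge1$ we put
\begin{equation}\label{e:R}
\nu_n:=\sum_{j<n}\mu_j,\qquad R_n:=\sum_{k\ge0}\nu_n^{*k}.
\end{equation}
So $R_n$ is the occupation measure of the walk before its first step of level at least $n$, and $\|R_n\|=(1-\|\nu_n\|)^{-1}$ is the mean time of that step.

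We use the following classical results.

\begin{thm}\label{t:known}
\begin{description}
\item{\rm(1)} {\rm(\cite{Az,Fu})} If $G$ is not amenable, then every admissible measure has a non-constant bounded harmonic function.
\item{\rm(2)} {\rm(Reiter's condition, see \cite{Pa})} If $N$ is an amenable locally compact second countable group, then there are absolutely continuous probability measures $v_i$ on $N$ such that $\|\delta_g*v_i-v_i\|\to0$ as $i\to\infty$ for every $g\in N$.
\item{\rm(3)} {\rm(\cite{Va}, see also \cite{HS})} If $G$ is finitely generated of exponential growth and $\mu$ is admissible, then $\sup_x\mu^{*k}(x)\le c_1\exp(-c_2k^{1/3})$ for all $k\ge 0$.
\item{\rm(4)} {\rm(see \cite{Sp})} A symmetric irreducible random walk on $\Z$ with finite first moment is recurrent. If its variance is finite, then the expected number of visits to $y\ge1$ before the first visit to $0$, starting from $y$, is at most $c_3y$.
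\end{description}
\end{thm}

\section{Oscillation of harmonic functions}

In this section $G$ is generated by a finite symmetric set $S$, $|x|$ is the word length and $B_L:=\{x:|x|\le L\}$. The first lemma is the analogue of \cite[Lemma 3.4]{KL}.

\begin{lemma}\label{l:flat}
Suppose that $G$ has subexponential growth. There are an admissible measure $\mu=\sum_{n\ge1}\mu_n$ and numbers $\beta_n\downarrow0$ with the following property. For every $n\ge2$ and every finite $F\subset G$ there is a finite set $D$ such that
$$
\frac{e^{-\beta_n|x|}}{1+2/n}\,\|R_n\|\,\Lambda_n(h)\;\le\;h(x)\;\le\;(1+2/n)\,e^{\beta_n|x|}\,\|R_n\|\,\Lambda_n(h)
$$
for all $x\in F$ and all $h$ harmonic in $D$, where $\Lambda_n(h):=\la\mu-\nu_n,h\ra$.
\end{lemma}

\begin{proof}
By the growth assumption, $Z(\beta):=\sum_xe^{-\beta|x|}$ is finite for every $\beta>0$. Put $\mu_0:=0$ and
$$\mu_n(x):=2^{-n}Z(\beta_n)^{-1}e^{-\beta_n|x|},\qquad n\ge1,$$
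where $\beta_1:=1$ and the other $\beta_n$ are chosen inductively. Given $\beta_1>\dots>\beta_{n-1}$, the sum $\sum_x\nu_n(x)e^{2\beta|x|}$ is finite for $2\beta<\beta_{n-1}$ and tends to $\|\nu_n\|<1$ as $\beta\downarrow0$. Since the word length is subadditive, we can choose $\beta_n\in(0,\beta_{n-1}/3)$ so that
\begin{equation}\label{e:expR}
\sum_wR_n(w)e^{2\beta_n|w|}\le\Big(1-\sum_x\nu_n(x)e^{2\beta_n|x|}\Big)^{-1}\le(1+1/n)\|R_n\|.
\end{equation}
The Cauchy--Schwarz inequality then gives
\begin{equation}\label{e:expR2}
\sum_wR_n(w)e^{-\beta_n|w|}\ge(1+1/n)^{-1}\|R_n\|.
\end{equation}
The kernel $J:=\mu-\nu_n=\sum_{j\ge n}\mu_j$ of the long jumps satisfies
\begin{equation}\label{e:Jflat}
e^{-\beta_n|y|}J(z)\le J(y^{-1}z)\le e^{\beta_n|y|}J(z),\qquad y,z\in G.
\end{equation}

Let $D=B_L\supset F$, and let $h$ be harmonic in $D$. Then $\Lambda_n(h)\le h(e)<\infty$. Let $R^D(x,y)$ be the total $\nu_n$-weight of the paths from $x$ to $y$ that stay in $D$. It increases to $R_n(x^{-1}y)$ as $L\to\infty$. We iterate the mean value identity along the steps of level less than $n$ that stay in $D$. The remainder after $k$ iterations is at most $\|\nu_n\|^k\max_Dh$, which tends to $0$. Hence, for $x\in F$,
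$$
h(x)=\sum_{y\in D}R^D(x,y)\sum_{z\in G}J(y^{-1}z)h(z)+\sum_{z\notin D}\sum_{y\in D}R^D(x,y)\nu_n(y^{-1}z)h(z)=:I+II.
$$
By \eqref{e:expR} and \eqref{e:Jflat},
$$
\Lambda_n(h)\sum_{y\in D}R^D(x,y)e^{-\beta_n|y|}\;\le\;I\;\le\;(1+1/n)e^{\beta_n|x|}\|R_n\|\Lambda_n(h).
$$
As $L\to\infty$, the sum on the left converges to a limit which is at least $(1+1/n)^{-1}e^{-\beta_n|x|}\|R_n\|$, by \eqref{e:expR2}.

For $z\notin D$, the coefficient of $h(z)$ in $II$ is at most
$$R_n(x^{-1}z)\le2\|R_n\|e^{2\beta_n|x|-2\beta_n|z|}\le c_1e^{-\beta_nL}J(z),$$
where $c_1$ depends only on $n$ and $F$. So $0\le II\le c_1e^{-\beta_nL}\Lambda_n(h)$. The lemma follows by taking $L$ large, independently of $h$.
\end{proof}

For the converse we chain along geodesics, an idea taken from \cite{AK}.

\begin{lemma}\label{l:green}
Suppose that $G$ has exponential growth and $\mu$ is admissible. Then $\Gamma:=\sum_{k\ge0}\mu^{*k}$ is finite, and for some $s\in S$ the Martin kernel $\Gamma(s^{-1}y)/\Gamma(y)$ does not tend to $1$ as $|y|\to\infty$.
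\end{lemma}

\begin{proof}
By Theorem \ref{t:known}(3), for $L\ge1$,
$$\sum_{y\in B_L}\Gamma(y)\le\sum_{k\ge0}\min\big\{1,\;c_1(\#S+1)^Le^{-c_2k^{1/3}}\big\}\le c_3L^3.$$
Suppose that all the ratios tend to $1$, and let $\eta>0$. Removing the letters of a geodesic word one at a time from the left, we obtain $\Gamma(y)\ge c_4(1+\eta)^{-|y|}$ for all $y$, with $c_4=c_4(\eta)$. Hence $\#B_L\le c_3c_4^{-1}L^3(1+\eta)^L$. Since $\eta$ is arbitrary, this contradicts exponential growth.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:osc}]
If the growth is subexponential, apply Lemma \ref{l:flat} with $n$ so large that $(1+2/n)^2\exp(2\beta_n\max_F|x|)\le1+\eta$.

Suppose that the growth is exponential. The function $x\mapsto\Gamma(x^{-1}y)$ is harmonic in $G\setminus\{y\}$. So (O) with $F=S\cup\{e\}$ would contradict Lemma \ref{l:green}.
\end{proof}

\section{Strong Liouville theorem}

We return to a general locally compact second countable group $G$. We consider probability measures of the form
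\begin{equation}\label{e:form}
\mu=\sum_{n\ge0}\mu_n,\qquad \mu_n=\alpha_nu_n+b_n\quad(n\ge1),
\end{equation}
where $\alpha_n\in(0,1]$, $u_n$ is an absolutely continuous probability measure, and $\mu_0$ and $b_n$ are positive measures. Steps drawn from $\alpha_nu_n$ are called \emph{flat}, and steps drawn from $b_n$ are called \emph{rough}. With the notation \eqref{e:R}, define
\begin{equation}\label{e:KE}
K_n:=\sum_{1\le j<n}R_j*b_j*R_{j+1},\qquad E_n(g):=\int_G\big|\delta_{gw}*u_n-\delta_w*u_n\big|\,R_n(dw).
\end{equation}
If $\varphi$ is a Borel density of $u_n$ with respect to left Haar measure, then $E_n(g)$ has the density
$$x\mapsto\int_G|\varphi(w^{-1}g^{-1}x)-\varphi(w^{-1}x)|\,R_n(dw),$$
which is jointly measurable in $(g,x)$. Note that $\nu_n$, $R_n$ and $K_n$ depend only on the levels below $n$. Our assumption on \eqref{e:form} is the following.

\medskip
\noindent{\bf (A)} : {\it For every $n\ge1$ there is an integer $k_n\ge1$ such that}
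$$b_n\ge\nu_n^{*k_n}+K_n*b_n.$$

We record the type of each step by a letter. The letter $0$ has level $0$ and carries the measure $\mu_0$. For $n\ge1$, the letters $(n,\mathrm{flat})$ and $(n,\mathrm{rough})$ have level $n$ and carry $\alpha_nu_n$ and $b_n$, respectively. For a finite word $\mathbf w$, let $\mu_{\mathbf w}$ be the convolution of the measures carried by its letters, in order. The sum of $\mu_{\mathbf w}$ over all words whose letters have level less than $n$, including the empty word, is $R_n$.

Let $h$ be harmonic. By \eqref{e:harm} and Kolmogorov's extension theorem, there is a measure $\mathbf P_h$ of total mass $h(e)$ on infinite sequences of letters such that
$$\mathbf P_h(\text{the sequence begins with }\mathbf w)=\la\mu_{\mathbf w},h\ra.$$
Up to normalization, it is the law of the step types of Doob's $h$-process. A letter in a word or sequence is a \emph{record} if its level is positive and exceeds the levels of all earlier letters.

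\begin{lemma}\label{l:rec}
Assume {\rm(A)} and let $h$ be harmonic. Then $\mathbf P_h$-almost every sequence contains infinitely many flat records.
\end{lemma}

\begin{proof}
Since $\sum_nb_n\le\mu$, we have
\begin{equation}\label{e:sumb}
\sum_{n\ge1}\la b_n,h\ra\le h(e)<\infty.
\end{equation}
For $1\le j\le n$, condition (A) gives
$$\mathbf P_h(\text{all levels are less than }j)\le\la\nu_n^{*k_n},h\ra\le\la b_n,h\ra.$$
The right side tends to $0$ as $n\to\infty$. So almost every sequence has unbounded levels, and hence infinitely many records.

Let $H_j$ be the event that there is a rough record of level $j$ and that the next record is also rough. A sequence belongs to $H_j$ exactly when it begins with
$$\mathbf w\,(j,\mathrm{rough})\,\mathbf w'\,(n,\mathrm{rough}),$$
where the levels in $\mathbf w$ are less than $j$, the levels in $\mathbf w'$ are at most $j$, and $n>j$. This decomposition is unique. Therefore, by (A) and \eqref{e:sumb},
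$$\sum_{j\ge1}\mathbf P_h(H_j)=\sum_{j\ge1}\sum_{n>j}\la R_j*b_j*R_{j+1}*b_n,h\ra=\sum_{n\ge1}\la K_n*b_n,h\ra\le h(e).$$
By the Borel--Cantelli lemma, almost every sequence belongs to only finitely many $H_j$. So from some point on, at least one of any two successive records is flat.
\end{proof}

\begin{prop}\label{p:osc}
Assume {\rm(A)}. For every harmonic $h$, every $g\in G$ and every $k\ge1$,
$$|h(g)-h(e)|\le\sum_{n\ge k}\la E_n(g),h\ra.$$
In particular, $h(g)=h(e)$ whenever $\sum_n\la E_n(g),h\ra<\infty$.
\end{prop}

\begin{proof}
For $n\ge k$, let $A_n$ be the sum of $\mu_{\mathbf w}$ over the words $\mathbf w$ that have all levels less than $n$ and contain no flat record of level at least $k$. Then $A_n\le R_n$, and $A_n$ does not depend on $h$.

By Lemma \ref{l:rec}, almost every sequence has a first flat record of level at least $k$. Decomposing the total mass of $\mathbf P_h$ according to this record, we get
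$$h(e)=\sum_{n\ge k}\alpha_n\int_G\la\delta_w*u_n,h\ra\,A_n(dw).$$
The same identity for the harmonic function $h(g\,\cdot)$ reads
$$h(g)=\sum_{n\ge k}\alpha_n\int_G\la\delta_{gw}*u_n,h\ra\,A_n(dw).$$
Both right sides are finite. Subtract them and use $\alpha_n\le1$ and $A_n\le R_n$.
\end{proof}

The next lemma produces solutions of the inequality in (A). Let $\varpi\ge1$ be a Borel function with $\varpi(xy)\le\varpi(x)\varpi(y)$ and $\varpi(x^{-1})=\varpi(x)$.

\begin{lemma}\label{l:abs}
Let $K$ and $\sigma$ be positive measures with $\la K,\varpi\ra\le1/4$ and $\la\sigma,\varpi\ra<\infty$. Suppose that $\sigma$ is symmetric and absolutely continuous. Then there is a symmetric absolutely continuous measure $b\ge 0$ such that
$$b\ge\sigma+K*b\qquad\text{and}\qquad\la b,\varpi\ra\le2\la\sigma,\varpi\ra.$$
\end{lemma}

\begin{proof}
The map $T\nu:=K*\nu+\nu*\check K$ preserves positivity, symmetry and absolute continuity, and $\la T\nu,\varpi\ra\le\frac12\la\nu,\varpi\ra$. So $b:=\sum_{i\ge0}T^i\sigma$ satisfies the required bound, and $b=\sigma+Tb\ge\sigma+K*b$.
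\end{proof}

We can now prove the main result of this section. For bounded harmonic functions, invariance under an amenable normal subgroup was obtained in \cite{Ka}.

\begin{thm}\label{t:normal}
Let $N$ be a closed amenable normal subgroup of $G$, let $\theta$ be an admissible measure on $G$, and let $\eps\in(0,1)$. There is an admissible measure $\mu\ge(1-\eps)\theta$ such that every nonnegative $\mu$-harmonic function $h$ satisfies
$$h(xg)=h(x)\qquad\text{for all }x\in G,\ g\in N.$$
\end{thm}

\begin{proof}
Fix a probability measure $m$ on $N$ that is equivalent to the Haar measure of $N$. Put $\mu_0:=(1-\eps)\theta$. We construct symmetric absolutely continuous measures $\mu_n=\alpha_nu_n+b_n$ inductively, so that
\begin{equation}\label{e:mass}
\|\mu_n\|=\eps2^{-n}\qquad\text{and}\qquad\|b_n\|\le\tfrac12\eps^28^{-n}.
\end{equation}

Suppose that this has been done for the levels below $n$. Then $\|R_j\|=2^{j-1}/\eps$ for $1\le j\le n$, and so
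$$\|K_n\|\le\sum_{j\ge1}\frac{2^{2j-1}}{\eps^2}\cdot\frac{\eps^28^{-j}}2=\frac14.$$
Let $v_i$ be the measures on $N$ given by Theorem \ref{t:known}(2). We take $u_n:=v_i*\theta*\check v_i$ with $i$ large. This is a symmetric absolutely continuous probability measure on $G$. For $g\in N$ and $w\in G$ we have $w^{-1}gw\in N$ and
$$\|\delta_{gw}*u_n-\delta_w*u_n\|\le\|\delta_{w^{-1}gw}*v_i-v_i\|.$$
The right side is at most $2$ and tends to $0$ as $i\to\infty$. Since $R_n$ is finite, dominated convergence shows that the mass of
$$E_n:=\int_NE_n(g)\,m(dg)$$
tends to $0$ as $i\to\infty$. Also $\|\nu_n\|<1$. So we can choose $i$ and $k_n$ such that the symmetric absolutely continuous measure
\begin{equation}\label{e:seed}
\sigma_n:=\nu_n^{*k_n}+E_n+\check E_n
\end{equation}
has mass at most $\frac14\eps^28^{-n}$. Let $b_n$ be given by Lemma \ref{l:abs} with $\varpi\equiv1$, $K=K_n$ and $\sigma=\sigma_n$, and put $\alpha_n:=\eps2^{-n}-\|b_n\|>0$. This completes the induction.

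The measure $\mu=\sum_n\mu_n$ is admissible and satisfies (A), and $b_n\ge E_n$ for all $n$. Let $h$ be harmonic. By \eqref{e:sumb},
$$\int_N\sum_{n\ge1}\la E_n(g),h\ra\,m(dg)\le\sum_{n\ge1}\la b_n,h\ra<\infty.$$
So Proposition \ref{p:osc} gives $h(g)=h(e)$ for almost every $g\in N$. Applying this to $h(x\,\cdot)$, we find that for every $x\in G$,
$$h(xg)=h(x)\qquad\text{for almost every }g\in N.$$
Finally, fix $x\in G$ and $g_0\in N$. For almost every $g\in N$ we have both $h(xg_0g)=h(xg_0)$ and $h(xg_0g)=h(x)$. Hence $h(xg_0)=h(x)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
If $G$ is amenable, take $N=G$ in Theorem \ref{t:normal}. The converse is Theorem \ref{t:known}(1).
\end{proof}

Suppose that $G$ acts continuously on a locally compact second countable space $\Xi$. A Radon measure $\lambda$ on $\Xi$, possibly infinite, is \emph{$\mu$-stationary} if $\mu*\lambda=\lambda$, where $(\mu*\lambda)(A):=\int\lambda(s^{-1}A)\,\mu(ds)$.

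\begin{cor}\label{c:radon}
If $\mu$ has the strong Liouville property, then every $\mu$-stationary Radon measure is invariant. In particular, every amenable $G$ has an admissible measure for which this holds in all actions at once.
\end{cor}

\begin{proof}
Let $\lambda$ be stationary and let $f\ge0$ be continuous with compact support. The function $h(g):=\int f(g\zeta)\,\lambda(d\zeta)$ is finite and continuous, and it is harmonic by stationarity. So it is constant.
\end{proof}

\section{The lamplighter group}

In this section $G=\Z_2\wr\Z$. Its elements are pairs $\gamma=(f,x)$, where $f:\Z\to\Z_2$ has finite support and $x\in\Z$. The product is
$$(f,x)(f',x')=\big(f+f'(\cdot-x),\,x+x'\big).$$
Put $\pi(\gamma):=x$, $t:=(0,1)$ and $a_i:=(\mathbf 1_{\{i\}},0)$. Let $\rho(\gamma)$ be the diameter of the set $\{0,x\}\cup\operatorname{supp}f$. Then $\rho$ is subadditive, $\rho(\gamma^{-1})=\rho(\gamma)\ge|\pi(\gamma)|$, and $1+\rho(\gamma)$ is comparable to $1+|\gamma|$. Moreover,
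\begin{equation}\label{e:diam}
\rho(s_1\cdots s_k)\le2\max_{1\le i\le k}\big(|\pi(s_1\cdots s_{i-1})|+\rho(s_i)\big).
\end{equation}
For $\ell>0$ we write $\|\nu\|_\ell:=\sum_\gamma\nu(\gamma)e^{\rho(\gamma)/\ell}$. This norm is submultiplicative, invariant under inversion and nonincreasing in $\ell$.

\begin{proof}[Proof of Theorem \ref{t:lamp}(1)]
We repeat the construction of Section 4 with explicit parameters. Let
$$\ell_n:=2^{(n+n_0)^2}\quad(n\ge0),\qquad\epsilon_n:=3\ell_{n-1}^{-2}\quad(n\ge1),$$
where $n_0$ is a large absolute constant. In particular we require $\epsilon_1<1$ and $361\sum_j\ell_j^{-1}\le1/4$. Put $\mu_0:=\frac12(1-\epsilon_1)(\delta_t+\delta_{t^{-1}})$. Let $u_n$ be the uniform measure on the finite subgroup generated by $\{a_i:|i|\le\ell_n\}$. On this subgroup $\pi=0$ and $\rho\le2\ell_n$.

We construct symmetric $\mu_n=\alpha_nu_n+b_n$ inductively, so that
\begin{equation}\label{e:ind}
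\|\mu_n\|=\epsilon_n-\epsilon_{n+1}\qquad\text{and}\qquad\|b_n\|_{\ell_n}\le\ell_n^{-9}.
\end{equation}
Suppose that this has been done for the levels below $n$, and write $\ell:=\ell_{n-1}$.

\medskip
{\it Step 1: the measures $R_n$ and $K_n$.} For $j<n$, the power series of $\cosh$ gives
$$\cosh(y/\ell)-1\le(\ell_j/\ell)^2e^{|y|/\ell_j}.$$
Since $\|\nu_n\|=1-3\ell^{-2}$ and $\cosh(1/\ell)-1\le\ell^{-2}$, it follows that
$$q:=\sum_s\nu_n(s)\cosh(\pi(s)/\ell)\le1-3\ell^{-2}+\ell^{-2}+\ell^{-2}\sum_{1\le j<n}\ell_j^{-7}\le1-\ell^{-2}.$$
By symmetry $\sum_\gamma\nu_n^{*k}(\gamma)e^{\pm\pi(\gamma)/\ell}=q^k$. We also have $\|\nu_n\|\le q$ and $\|\nu_n\|_\ell\le e^2+1\le9$. By \eqref{e:diam},
$$e^{\rho(s_1\cdots s_k)/(2\ell)}\le\sum_{i=1}^ke^{|\pi(s_1\cdots s_{i-1})|/\ell}\,e^{\rho(s_i)/\ell}.$$
Therefore
\begin{equation}\label{e:Rbound}
\|\nu_n^{*k}\|_{2\ell}\le18k(1-\ell^{-2})^{k-1}\quad(k\ge1),\qquad\|R_n\|_{2\ell}\le19\ell^4.
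\end{equation}
The same bounds hold at the earlier levels. Since $\ell_n\ge2\ell_j$ for $j<n$,
$$\|K_n\|_{\ell_n}\le\sum_{1\le j<n}19\ell_{j-1}^4\cdot\ell_j^{-9}\cdot19\ell_j^4\le\frac14.$$

\medskip
{\it Step 2: the exceptional paths.} Put $E_n:=\sum_{|i|\le n}E_n(a_i)$, and note that $n\le\ell_n/2$. We have $a_iw=wa_{i-\pi(w)}$. So if $|i|\le n$ and $|\pi(w)|\le\ell_n/2$, then $\delta_{a_iw}*u_n=\delta_w*u_n$, and $w$ does not contribute to $E_n(a_i)$.

Every other $w$ has $\rho(w)>\ell_n/2$. For such $w$,
$$\|\delta_{a_iw}*u_n\|_{\ell_n}+\|\delta_w*u_n\|_{\ell_n}\le2e^3e^{\rho(w)/\ell_n}\le2e^4\,e^{-\ell_n/(4\ell)}\,e^{\rho(w)/(2\ell)}.$$
Together with \eqref{e:Rbound} this gives
$$\|E_n\|_{\ell_n}\le38e^4(2n+1)\,\ell^4e^{-\ell_n/(4\ell)}\le\tfrac18\ell_n^{-9}.$$
The last inequality holds for all $n\ge1$ if $n_0$ is large, because $\ell_n/\ell=2^{2(n+n_0)-1}$ while $\log_2\ell_n=(n+n_0)^2$.

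By \eqref{e:Rbound} we can choose $k_n\ge n$ with $\|\nu_n^{*k_n}\|_{\ell_n}\le\frac14\ell_n^{-9}$. Define $\sigma_n$ by \eqref{e:seed}, and let $b_n$ be given by Lemma \ref{l:abs} with $\varpi=e^{\rho/\ell_n}$, $K=K_n$ and $\sigma=\sigma_n$. Then $\|b_n\|_{\ell_n}\le\ell_n^{-9}$. Setting $\alpha_n:=\epsilon_n-\epsilon_{n+1}-\|b_n\|>0$ completes the induction.

\medskip
{\it Step 3: conclusion.} The probability measure $\mu=\sum_n\mu_n$ is symmetric and satisfies (A). It has full support, because $\mu\ge\nu_n^{*k_n}$ with $k_n\ge n$, and $\nu_n$ charges $e$, $a_0$ and $t^{\pm1}$ for $n\ge2$. For $0<p<2$,
$$\sum_s\rho(s)^p\mu(s)\le1+\sum_{n\ge1}\Big(3\ell_{n-1}^{-2}(2\ell_n)^p+2\ell_n^{p-9}\Big)<\infty.$$

Let $h$ be harmonic. Since $E_n(a_i)\le b_n$ for $n\ge|i|$, Proposition \ref{p:osc} and \eqref{e:sumb} give $h(a_i)=h(e)$ for every $i$. Applying this to the left translates of $h$, we get $h(\gamma a_i)=h(\gamma)$ for all $\gamma$ and $i$. So $h$ depends only on $\pi(\gamma)$, and it defines a nonnegative harmonic function of the projected walk on $\Z$. That walk is recurrent by Theorem \ref{t:known}(4), and hence $h$ is constant.
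\end{proof}

For the second part we construct a stationary Radon measure, following the classical route through recurrence \cite{Li,BBE}. Let $\Xi$ be the set of functions $\zeta:\Z\to\Z_2$ that vanish on some left half-line. Put
$$O_j:=\{\zeta\in\Xi:\zeta(i)=0\text{ for all }i\le j\}.$$
We give each $O_j$ the product topology and declare it open. Then $\Xi$ is locally compact, and $G$ acts on it by $(f,x)\zeta:=f+\zeta(\cdot-x)$. The sets $O_j=t^jO_0$ are compact and cover $\Xi$, and
\begin{equation}\label{e:split}
O_0=tO_0\,\sqcup\,a_1tO_0.
\end{equation}
Let $\mu$ be as in Theorem \ref{t:lamp}(2). Let $s_1,s_2,\dots$ be independent with law $\mu$, and put $X_k:=s_1\cdots s_k$.

\begin{lemma}\label{l:div}
For every integer $j\ge0$, $\ \sum_k\P(X_kO_{-j}\subset O_0)=\infty$.
\end{lemma}

\begin{proof}
For an integer $x\ge1$, let $Y_k:=x+\pi(X_k)$ and
$$T:=\inf\{i\ge1:\rho(s_i)\ge Y_{i-1}\}.$$
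On $\{T>k\}$ we have $Y_0,\dots,Y_k>0$, and $t^xX_k=(f,Y_k)$ with $f\in O_0$.

We claim that $\E T=\infty$ when $x$ is large. Suppose that $\E T<\infty$. Since $Y_T\le2\rho(s_T)$, Wald's identity gives
$$x=\E Y_T\le2\sum_{y\ge1}\Big(\sum_{k\ge0}\P(T>k,\,Y_k=y)\Big)\,\E[\rho(s_1);\,\rho(s_1)\ge y].$$
The inner sum is at most $g_0(x,y)$, the Green function of the projected walk killed at $0$. This function is symmetric and satisfies $g_0(x,y)\le g_0(y,y)$. So $g_0(x,y)\le c_1\min\{x,y\}$ by Theorem \ref{t:known}(4), and
$$1\le2c_1\sum_{y\ge1}\min\{1,y/x\}\,\E[\rho(s_1);\,\rho(s_1)\ge y].$$
Now $\sum_y\E[\rho(s_1);\,\rho(s_1)\ge y]=\E\rho(s_1)^2<\infty$. By dominated convergence the right side tends to $0$ as $x\to\infty$, which proves the claim.

Fix $x$ with $\E T=\infty$, and choose $r$ with $\mu^{*r}(t^{j+x})>0$. On $\{T>k\}$ we have $t^{j+x}X_kO_{-j}\subset O_0$. Hence
$$\P(X_{r+k}O_{-j}\subset O_0)\ge\mu^{*r}(t^{j+x})\,\P(T>k),$$
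and the lemma follows by summing over $k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:lamp}(2)]
Let $\lambda_n$ be the sum over $k<n$ of the laws of $X_k\mathbf 0$, where $\mathbf 0\in\Xi$ is the zero function. By Lemma \ref{l:div}, $Z_n:=\lambda_n(O_0)\to\infty$. Given $\gamma\in G$, choose $r$ with $\mu^{*r}(\gamma)>0$. Then
$$\mu^{*r}(\gamma)\,\lambda_n(\gamma^{-1}O_0)\le(\mu^{*r}*\lambda_n)(O_0)\le Z_n+r.$$
So the measures $\lambda_n/Z_n$ are uniformly bounded on compact sets. A subsequence converges vaguely to a Radon measure $\lambda$, and $\lambda(O_0)=1$ because $O_0$ is compact and open.

Since $\|\mu*\lambda_n-\lambda_n\|\le2$, Fatou's lemma gives $\mu*\lambda\le\lambda$. Put $\sigma:=\lambda-\mu*\lambda$. For every $j\ge0$, telescoping yields
$$\sigma(O_{-j})\sum_k\P(X_kO_{-j}\subset O_0)\le\sum_k(\mu^{*k}*\sigma)(O_0)\le\lambda(O_0)=1.$$
By Lemma \ref{l:div}, $\sigma=0$. Thus $\lambda$ is stationary, and $h(\gamma):=\lambda(\gamma^{-1}O_0)$ is harmonic with $h(e)=1$. It is positive because the walk is irreducible. By \eqref{e:split}, $h(t^{-1})+h((a_1t)^{-1})=1$, so $h$ is not constant.
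\end{proof}

Alhalimi, Hutchcroft, Pan, Tamuz and Zheng \cite{AHPTZ} proved that for a non-degenerate finitely supported measure, every co-compact action on a locally compact space has a nonzero stationary Radon measure. The action on $\Xi$ is co-compact, and by \eqref{e:split} it has no nonzero invariant Radon measure. By Corollary \ref{c:radon}, it has no nonzero stationary Radon measure for the walk of Theorem \ref{t:lamp}(1). So neither in \cite{AK} nor in \cite{AHPTZ} can finite support be replaced by a finite moment of order less than two, even for symmetric measures.

\end{document}
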